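\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\GL{{\rm GL}}
\def\tr{{\rm tr}}
\def\n{{\rm n}}
\def\LL{\mathcal{L}}
\def\HH{\mathcal{H}}
\def\FF{\mathcal{F}}
\def\GG{\mathcal{G}}
\def\VV{\mathcal{V}}
\def\XX{\mathfrak{X}}
\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\ve{\varepsilon}

\begin{document}

\title[Non-vanishing of Rankin-Selberg Convolutions]{Positive Proportion of Non-vanishing for Rankin-Selberg Convolutions: Twists of Half the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\Q$, and let $\lfloor n/2\rfloor\leq k<n$. We prove that $L(\frac12,\pi\times\sigma)\neq0$ for a positive proportion of the Maass cusp forms $\sigma$ on $\GL_k$, ordered by analytic conductor. The proportion is in natural density, and no hypothesis is made on the temperedness, self-duality or ramification of $\pi$.
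\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Many constructions in arithmetic depend on the existence of a twist of a given $L$-function that does not vanish at the central point. For a cuspidal representation $\pi$ of $\GL_n$, the natural twists are the Rankin-Selberg $L$-functions $L(s,\pi\times\sigma)$, where $\sigma$ is cuspidal on $\GL_k$. One expects almost all of their central values to be non-zero. The difficulty of proving anything in this direction grows with the ratio $n/k$, since the conductor then becomes large compared with the number of available twists. For $k=1$, infinitely many non-vanishing twists were found by Shimura \cite{shimura} and Rohrlich \cite{rohrlich} when $n=2$, by Luo \cite{luo} when $n=3$, and by Radziwi{\l}{\l} and Yang \cite{RY} when $n=4$. For $k=2$, the case $n=3$ was studied by Li \cite{li}. Blomer, Li, and Miller \cite{BLM} raised the problem for general $k<n$, asking in addition that $\sigma$ be self-dual, and solved it for $(n,k)=(4,2)$ and self-dual $\pi$ of level one. In arbitrary rank, Jana and Nunes \cite{JN} obtained infinitely many non-vanishing twists with $k=n-1$ under temperedness assumptions, and Yang \cite{yang} proved quantitative results in which the form on the larger group varies.

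The stronger assertion that a positive proportion of the central values are non-zero is known for several families of small degree; see, for instance, Iwaniec-Sarnak \cite{IS}, Kowalski-Michel-VanderKam \cite{KMV}, and, for $(n,k)=(2,1)$, Blomer et al.\ \cite{BFKMMS}. We establish it for every $\pi$ and for twists of rank down to $\lfloor n/2\rfloor$. Let $\mathfrak{F}_k(Q)$ be the set of cuspidal automorphic representations of $\GL_k(\A_\Q)$ that have a central character of finite order, are spherical at infinity, and have analytic conductor at most $Q$. By a theorem of Brumley and Mili\'cevi\'c \cite{BM}, we have $|\mathfrak{F}_k(Q)|\asymp Q^{k+1}$.

\begin{thm}\label{thm:main}
Let $n\geq2$, let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A_\Q)$, and let $\lfloor n/2\rfloor\leq k<n$. There is a constant $c=c(\pi)>0$ such that
\[
\#\left\{\sigma\in\mathfrak{F}_k(Q)\,:\,\left|L\left(\tfrac12,\pi\times\sigma\right)\right|\geq\frac{c}{\sqrt{\log Q}}\right\}\geq c\,Q^{k+1}
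\]
for all sufficiently large $Q$. In particular, $L(\frac12,\pi\times\sigma)\neq0$ for a positive proportion of $\sigma\in\mathfrak{F}_k(Q)$.
\end{thm}

Here $L$ denotes the finite part of the $L$-function. Replacing $\pi$ by $\pi\otimes|\det|^{it}$ gives the same statement at any point of the critical line. The extreme case $n=2k+1$ includes $\GL_5\times\GL_2$ and $\GL_7\times\GL_3$. The twists that we produce have ramified central characters, and we prove nothing about self-dual twists.

The proof uses mollified moments, and two obstacles have to be overcome. The first is that the coefficients of the forms $\sigma$ are not orthogonal in the range that the size of the family would suggest. Iwaniec and Li \cite{IL} observed this for $\Gamma_1(q)$ when $k=2$. We realize a Dirichlet polynomial in these coefficients as a function on a space of lattices of rank $k+1$, so that averaging over the family becomes a count of lattice points. The failure of orthogonality is then confined to lattices with a very short vector. For polynomials built from $\pi$, an exact functional equation shows that such lattices carry little mass. This gives an asymptotic large sieve, in the sense of Conrey-Iwaniec-Soundararajan \cite{CIS}, for these polynomials; see \cite{CKLT} for recent work with $k=1$ and $n\leq3$. For $k=2$, the idea of repairing the large sieve with the functional equations of $\pi$ appears in the work of Young \cite{young} and Chandee-Li \cite{CL}.

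The second obstacle is that we have no usable formula for averages against the root number. We circumvent it by twisting $\pi$ by a fixed finite set of characters, chosen so that all the twists share one root number up to constants. Their mollified dual sums turn out to be asymptotically orthogonal, so the root number cannot correlate with all of them.

Section~\ref{sec:background} collects notation and the results that we quote. In Section~\ref{sec:proof}, we construct the family, state an orthogonality relation (Proposition~\ref{prop:orth}) and two lemmas, and deduce the theorem. The mollified moments are computed from the orthogonality relation in Section~\ref{sec:diag}, and the relation itself is proved in Section~\ref{sec:off}. Section~\ref{sec:weights} treats the spectral decomposition and removes the harmonic weights.

\section{Notations and Preliminaries}\label{sec:background}

\subsection{Groups and Heights}
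We put $m=k+1$, so that $2\leq m\leq n\leq 2m-1$, and $\LL=\log Q$. The letter $C$ denotes positive constants that depend only on $n$ and may change from line to line. Implied constants may depend on $\pi$ and on the auxiliary data fixed in Section~\ref{sec:proof}, but never on $Q$ or $\sigma$.

Let $\A$ be the ad\`eles of $\Q$ and $\psi$ the standard character of $\A/\Q$. We embed $G_j=\GL_j$ in the upper left corner of $G=G_n$, whose center is $Z$. The standard row vectors are denoted by $e_j$. Let $U_j\subset G_j$ be the upper triangular unipotent group, $P_j\subset G_j$ the subgroup with last row $e_j$, and $Y_j\subset G$ the unipotent radical of the standard parabolic subgroup of type $(j,1,\dots,1)$. We also write $\psi$ for the character $\psi(\sum_iu_{i,i+1})$ of $U_n(\A)$ and for its restrictions.

We abbreviate $H=G_k$, $K_p=H(\Z_p)$, and $P=P_m$. The elements of $P$ are
\[
h=\n(x)g,\qquad \n(x)=\begin{pmatrix}1_k&x\\0&1\end{pmatrix},\qquad g\in H,
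\]
and $dh=dx\,dg$ is a right Haar measure. Measures are normalized so that $\Z_p$, $K_p$, and ad\`elic quotients of unipotent groups have volume one. Let $H^1$ and $P^1$ be the groups of ad\`elic points with $|\det|=1$, and put $[H]=H(\Q)\backslash H^1$ and $[P]=P(\Q)\backslash P^1$. We regard $\R_+$ as the positive scalars in $H(\R)$ and identify $H^1$ with $H(\A)/\R_+$. The element of $\R_+$ with determinant $e^{-\tau}$ is denoted by $z_\tau$.

The height $\|\cdot\|$ of an ad\`elic vector is the product of the Euclidean norm at infinity and the maximum norms at the primes. We view $\PP^{j-1}(\Q)$ as the set of lines of column vectors supported on the first $j$ coordinates. For $g\in G(\A)$, define
\[
N(g)=\frac{\|e_ng\|^n}{|\det g|},\qquad r_v(g)=\|e_ng\|\,\|g^{-1}v\|,\qquad r(g)=\min_{v\in\PP^{m-1}(\Q)}r_v(g).
\]
The numbers $r_v(g)$ in this minimum are the lengths of the primitive vectors of the lattice $\|e_ng\|\,g_\infty^{-1}(\Q^m\cap g_f\widehat\Z^n)$, which has rank $m$. Therefore
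\begin{equation}\label{eqn:packing}
r(g)^{-t}\leq\sum_{v\in\PP^{m-1}(\Q)}r_v(g)^{-t}\ll_t r(g)^{-t}\qquad(t>m).
\end{equation}
For $h\in P(\A)$, this lattice has covolume $N(h)=|\det h|^{-1}$. By Minkowski's theorem,
\[
\Delta(h):=N(h)\,r(h)^{-m}\gg1 .
\]

\subsection{Fourier Coefficients}\label{sec:fourier}
Let $\varphi$ be a smooth vector in a unitary cuspidal representation of $G(\A)$. For $1\leq j\leq n$, put
\[
\Phi_j(g)=\int_{Y_j(\Q)\backslash Y_j(\A)}\varphi(yg)\overline{\psi(y)}\,dy,\qquad X_j=Z(\A)Y_j(\A)P_j(\Q)\backslash G(\A).
\]
Thus $\Phi_n=\varphi$, the function $\Phi_1=W$ is the Whittaker function, and $|\Phi_j|$ is defined on $X_j$. Fourier expansion along the $j$-th column gives $\Phi_j(g)=\sum_\gamma\Phi_{j-1}(\gamma g)$, with $\gamma\in P_{j-1}(\Q)\backslash G_{j-1}(\Q)$; see \cite{cogdell}. By Parseval's identity and unfolding,
\begin{equation}\label{eqn:parseval}
\int_{X_j}|\Phi_j|^2f\,dg=\int_{X_{j-1}}|\Phi_{j-1}|^2f\,dg
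\end{equation}
for every $f\geq0$ that is left invariant under $Z(\A)Y_{j-1}(\A)G_{j-1}(\Q)$. We attach to $\varphi$ the function
\begin{equation}\label{eqn:F}
F(h)=|\det h|^{-\frac{n-m}2}\Phi_m(h)=|\det h|^{-\frac{n-m}2}\sum_{\gamma\in U_k(\Q)\backslash H(\Q)}W(\gamma h),\qquad h\in P(\A).
\end{equation}

At every place $v$, the restrictions to $G_{n-1}(\Q_v)$ of the Whittaker functions of a unitary generic representation of $G(\Q_v)$ include all of $C_c^\infty(U_{n-1}(\Q_v)\backslash G_{n-1}(\Q_v),\psi)$; see \cite{BZ} and \cite{jacquet}. Hence their restrictions to $H(\Q_v)$ include all of $C_c^\infty(U_k(\Q_v)\backslash H(\Q_v),\psi)$.

\subsection{Rankin-Selberg Convolutions}\label{sec:RS}
We use freely the analytic continuation, functional equation and convexity bound for Rankin-Selberg $L$-functions (see \cite{cogdell,JPSS,JS}). We write $a_\pi(\ell)$ for the Dirichlet coefficients of $L(s,\pi)$, and $\alpha_p$ for the Satake parameters at an unramified prime. By \cite{LRS,MS}, the local exponents of $\pi$ at all places are at most $\frac12-\frac1{n^2+1}$ in absolute value. For unramified $p$, put
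\[
x_p=\frac{|a_\pi(p)|^2}p,\qquad y_p=\sum_{j\geq2}\frac{a_{\pi\times\tilde\pi}(p^j)}{p^j},\qquad \ve_p=x_p^2+\frac{x_p}p+y_p .
\]
Jiang \cite{jiang} proved that $\sum_py_p<\infty$. Since $x_p\ll p^{-2/(n^2+1)}$ and $\sum_px_pp^{-s}$ converges for $s>0$, it follows that
\begin{equation}\label{eqn:H}
\sum_p\ve_p<\infty .
\end{equation}

Let $\sigma_p$ be a generic representation of $H(\Q_p)$ that has the same conductor $p^a$ as its central character. If $a=0$, let $\beta_p$ be its $k$-tuple of Satake parameters. If $a\geq1$, the equality of conductors forces the Langlands parameter of $\sigma_p$ to be the sum of one ramified character and $k-1$ unramified ones. In that case, $\beta_p$ consists of the $k-1$ Satake parameters followed by $0$. Let $K_1(p^a)\subset K_p$ be the subgroup with last row congruent to $e_k$ modulo $p^a$. Every $K_1(p^a)$-invariant Whittaker function $W'$ of $\sigma_p$ satisfies
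\begin{equation}\label{eqn:shintani}
W'(p^\lambda)=\delta_k^{1/2}(p^\lambda)\,s_\lambda(\beta_p)\,W'(1)
\end{equation}
for dominant $\lambda\in\Z^k$, provided that $\lambda_k=0$ when $a\geq1$ (see \cite{matringe,miyauchi,shintani}). Here $p^\lambda={\rm diag}(p^{\lambda_1},\dots,p^{\lambda_k})$, the function $\delta_k$ is the modulus character of the Borel subgroup, and $s_\lambda$ is the Schur function. If $\pi_p$ is unramified, Cauchy's identity gives
\begin{equation}\label{eqn:cauchy}
L(s,\pi_p\times\sigma_p)=\sum_{\lambda_1\geq\dots\geq\lambda_k\geq0}s_\lambda(\alpha_p)s_\lambda(\beta_p)p^{-|\lambda|s}.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The Family}\label{sec:family}
Take a product of distinct primes that are congruent to $1$ modulo $2n$ and at which $\pi$ is unramified. Let $\XX$ be the group of Dirichlet characters $\omega$ to this modulus with $\omega^n=1$. These characters are even, and $|\XX|$ can be made as large as we wish. Let $S$ be a finite set of primes that contains the primes just chosen and those at which $\pi$ ramifies. The sizes of $\XX$ and $S$ will be specified in Section~\ref{sec:conclusion}.

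For $p\in S$, fix a unitary supercuspidal representation $\sigma_p^0$ of $H(\Q_p)$ such that, for all $\omega\in\XX$,
\begin{equation}\label{eqn:stable}
L(s,\pi_p\omega_p\times\sigma^0_p)=1,\quad\text{and the conductor of $\pi_p\omega_p\times\sigma_p^0$ is independent of $\omega$.}
\end{equation}
Any supercuspidal representation twisted by a sufficiently ramified character has these properties. Let $\xi_p$ be a Whittaker function of $\tilde\sigma_p^0$ that is non-zero at the identity, multiplied by the characteristic function of $|\det|_p=1$. It is compactly supported modulo $U_k(\Q_p)$. Fix also a non-zero $\xi_\infty\in C_c^\infty(U_k(\R)\R_+\backslash H(\R)/{\rm O}(k),\psi)$, and scale $\xi=\xi_\infty\prod_{p\in S}\xi_p$ to have $L^2$-norm one. Finally, fix $w\in C_c^\infty((\frac12,2))$ with $w\geq0$, $w(1)>0$, and $w(y)=w(1/y)$. Its Mellin transform $\tilde w(u)=\int w(y)y^u\,d^\times y$ is even, and we normalize $\tilde w(0)=1$.

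Let $\mathcal{A}$ be the tensor product, over $p\notin S$, of the algebras of symmetric Laurent polynomials in $k$ variables. We regard its elements as class functions on $\prod_{p\notin S}{\rm U}(k)$, so that the products of Schur functions form an orthonormal basis. We write $\tr_p$ for the trace on the $p$-th factor, and $\tr_d=\prod_{p|d}\tr_p$ for squarefree $d$.

Let $W_{p,\lambda}$ be the right $K_p$-invariant $\psi$-Whittaker function supported on $U_k(\Q_p)p^\lambda K_p$ whose value at $p^\lambda$ is $\delta_k^{1/2}(p^\lambda)$. The assignment $\otimes_ps_{\lambda(p)}\mapsto\xi\prod_pW_{p,\lambda(p)}$ extends to a linear isometry $D\mapsto W_D$ from $\mathcal{A}$ into $L^2(U_k(\A)\backslash H^1,\psi)$. We put $W_D(\n(x)g)=\psi(e_kx)W_D(g)$ and form the Poincar\'e series
\[
f_D(h)=\sum_{\gamma\in U_k(\Q)\backslash H(\Q)}W_D(\gamma h),\qquad h\in P^1 .
\]
It is smooth and compactly supported on $[P]$. Applying Parseval's identity column by column, as in \eqref{eqn:parseval}, gives
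\begin{equation}\label{eqn:isometry}
\int_{[P]}f_{D_1}\overline{f_{D_2}}\,dh=\langle D_1,D_2\rangle .
\end{equation}

For $x\in(\Q/\Z)^k$, let $q(x)$ be its order. We lift $x$ to a finite ad\`elic vector that vanishes at the primes not dividing $q(x)$. Let $\HH$ be the Hilbert space of functions $f(g,x)$ with norm
\[
\|f\|^2=\frac1{c_SQ^m}\sum_{(q(x),S)=1}w\left(\frac{q(x)}Q\right)\int_{[H]}|f(g,x)|^2\,dg,
\]
where
\[
c_S=\prod_{p\in S}(1-p^{-1})\prod_{p\notin S}(1-p^{-m})\int_0^\infty w(t)t^k\,dt .
\]
From now on, $d$ denotes a squarefree integer coprime to $S$. If $D$ involves no negative powers at $p$, then $f_D$ is right invariant under $\n(\Z_p^k)$. If this holds for all $p\nmid d$, we obtain a well-defined vector $[D]_d\in\HH$ by setting
\[
[D]_d(g,x)=\mathbf{1}_{(q(x),d)=1}\,f_D(g\,\n(x)).
\]
We put $E=[1]_1$. Note that $\langle[D_1]_{d_1},[D_2]_{d_2}\rangle=\langle[D_1]_d,[D_2]_d\rangle$ with $d={\rm lcm}(d_1,d_2)$.

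Define $\mathfrak{a}(\ell)\in\mathcal{A}$ multiplicatively by $\mathfrak{a}(p^j)=\sum_\lambda s_\lambda(\alpha_p)s_\lambda$, where $\lambda$ runs over the partitions of $j$ into at most $k$ parts. For $\omega\in\XX$ and $\tau\in\R$, put
\[
D_{\omega,\tau}=\sum_{(\ell,S)=1}\frac{\omega(\ell)\mathfrak{a}(\ell)}{\sqrt\ell}\,w(\ell e^{-\tau}).
\]
We have $D_{\omega,0}=w(1)$, and $D_{\omega,\tau}=0$ for $\tau\leq-1$. Our main analytic tool is the following relation, which is proved in Section~\ref{sec:off}.

\begin{prop}[Orthogonality relation]\label{prop:orth}
Let $d\leq Q^{1/8}$. For $i=1,2$, let $\omega_i\in\XX$ and $\tau_i\leq(\frac n2+\frac18)\LL$, and let $D_i$ be the product of $D_{\omega_i,\tau_i}$ with one of $1$, $\tr_p$, $\overline{\tr}_p$, $|\tr_p|^2$ for each $p|d$. Then
\[
\langle[D_1]_d,[D_2]_d\rangle=\rho(d)\langle D_1,D_2\rangle+O(d^CQ^{-\delta}),\qquad\rho(d)=\prod_{p|d}\frac{1-p^{-1}}{1-p^{-m}},\qquad\delta=\frac1{20m^2}.
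\]
If the first Poincar\'e series is formed with another function $\xi'_\infty$ in place of $\xi_\infty$, the same holds with the main term multiplied by $\langle\xi'_\infty,\xi_\infty\rangle/\|\xi_\infty\|^2$.
\end{prop}

In particular, $\|E\|=1+o(1)$. Let $\FF$ be the set of cuspidal representations $\sigma$ of $H(\A)$, trivial on $\R_+$, with the following properties: $\sigma_\infty$ is spherical; $\sigma_p$ is an unramified twist of $\sigma_p^0$ for $p\in S$; and the conductors of $\sigma$ and of its central character have the same prime-to-$S$ part $q=q(\sigma)\in[Q/2,2Q]$. For $\sigma\in\FF$, let $\HH_\sigma\subset\HH$ consist of the functions that are supported on $q(x)=q(\sigma)$ and that lie, as functions of $g$, in the closure of $\overline\sigma$. These spaces are mutually orthogonal. Let $E_\sigma$ be the projection of $E$ to $\HH_\sigma$, and define the harmonic weight
\[
\nu(\sigma)=\|E_\sigma\|^2 .
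\]
We write $D(\sigma)$ for the value of $D$ at $(\beta_p)_{p\notin S}$.

\begin{lemma}\label{lem:weights}
The family $\FF$ has the following properties.
\begin{enumerate}
\item The projection of $[D]_d$ to $\HH_\sigma$ is $D(\sigma)E_\sigma$ if $(q(\sigma),d)=1$, and is zero otherwise.
\item Let $\eta>0$, and suppose that $S$ contains all primes up to a bound depending only on $\eta$. For large $Q$, there is a set $\GG\subset\FF$ with $\nu(\GG)\geq1-\eta$ on which $\nu(\sigma)\ll Q^{-m}$, and on which the Langlands parameters of $\sigma_\infty$ are $O(1)$ with real parts smaller than $\frac1{2(n^2+1)}$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
See Section~\ref{sec:weights}.
\end{proof}

\subsection{Mollified Moments}\label{sec:moments}
Fix a smooth real function $V$ on $\R$ with $V(t)+V(n-t)=1$ and $V(t)=0$ for $t\geq\frac n2+\frac1{16}$. Let $\theta>0$ be sufficiently small in terms of $n$, and fix a smooth real function $V_0$ with $V_0(0)=1$ and $V_0(t)=0$ for $t\geq\theta$. Define
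\[
A_\omega=\int_\R V\left(\frac\tau\LL\right)D_{\omega,\tau}\,d\tau,\qquad c_\omega(d)=\frac{\mu(d)a_\pi(d)\omega(d)}{\sqrt d}V_0\left(\frac{\log d}\LL\right).
\]
Our mollifier is $M_\omega(\sigma)=\sum_{(d,q(\sigma))=1}c_\omega(d)a_\sigma(d)$. We consider the vectors
\[
\bx_\omega=\sum_dc_\omega(d)\,[A_\omega\tr_d]_d\qquad\text{and}\qquad\by_\omega=\sum_d\overline{c_\omega(d)}\,[A_\omega\overline{\tr}_d]_d .
\]
By Lemma~\ref{lem:weights}, their projections to $\HH_\sigma$ are $A_\omega(\sigma)M_\omega(\sigma)E_\sigma$ and $A_\omega(\sigma)\overline{M_\omega(\sigma)}E_\sigma$.

\begin{lemma}\label{lem:moments}
Suppose that $S$ contains all primes up to a bound depending only on $\pi$. There is a constant $C_0\geq1$, depending only on $V$ and $V_0$, such that the following hold as $Q\to\infty$.
\begin{enumerate}
\item $\langle\bx_\omega,E\rangle=1+o(1)$.
\item $\|\bx_\omega\|^2\leq C_0+o(1)$ and $\|\by_\omega\|^2\leq C_0+o(1)$. The norm of $\bx_\omega$ remains bounded if $V$ is replaced by $V'$ or $V''$.
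\item $\langle\by_\omega,\by_{\omega'}\rangle=o(1)$ for $\omega\neq\omega'$.
\item $\sum_\FF\nu|M_\omega|^2\ll\LL$, and $\sum_\FF\nu|D_{\omega,\tau}|^2\ll\LL$ for $\tau\leq(\frac n2+\frac18)\LL$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Section~\ref{sec:diag}.
\end{proof}

It is essential that $C_0$ does not depend on $\XX$ or $S$. We now relate $A_\omega$ to the central value $L_\omega(\sigma)=L(\frac12,\pi\times\sigma\omega)$.

\begin{prop}[Approximate functional equation]\label{prop:afe}
Let $S$ and $\GG$ be as in Lemmas~\ref{lem:weights} and~\ref{lem:moments}. There are numbers $\kappa_\omega$ and $\epsilon(\sigma)$ of modulus one such that
\[
\sum_{\sigma\in\GG}\nu(\sigma)\,|M_\omega(\sigma)|\,\left|L_\omega(\sigma)-A_\omega(\sigma)-\kappa_\omega\epsilon(\sigma)\overline{A_\omega(\sigma)}\right|\ll\LL^{-1}.
\]
\end{prop}

\begin{proof}
We first examine how the functional equation depends on $\omega$. The archimedean factors do not depend on it. At $p\notin S$, the conductor exponent of $\pi_p\times\sigma_p$ is a multiple of $n$, so twisting by $\omega_p$ does not change the local root number. At $p\in S$, we have $\sigma_p=\sigma_p^0|\det|^{it}$. By \eqref{eqn:stable}, the local root number is that of $\pi_p\omega_p\times\sigma^0_p$ multiplied by a power of $p^{it}$ that is independent of $\omega$. The conductor of $\pi\times\sigma\omega$ is a constant multiple of $q^n$. Hence
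\[
L(\tfrac12-u,\pi\times\sigma\omega)=\kappa_\omega\epsilon(\sigma)\,Q^{nu}\,\Gamma_\sigma(u)\,L(\tfrac12+u,\tilde\pi\times\tilde\sigma\overline\omega),
\]
where $|\kappa_\omega|=|\epsilon(\sigma)|=1$ and $\Gamma_\sigma(0)=1$. Uniformly for $\sigma\in\GG$, the function $\Gamma_\sigma$ is holomorphic and polynomially bounded in vertical strips in $\Re(u)\geq-\frac1{4(n^2+1)}$.

The function $\Theta(z)=-\int V'(t)e^{z(t-n/2)}dt$ is entire and even, with $\Theta(0)=1$. For $b>0$, we have
\[
V\left(\frac\tau\LL\right)=\frac1{2\pi i}\int_{(b)}\Theta(u\LL)Q^{nu/2}e^{-u\tau}\frac{du}u .
\]
Together with \eqref{eqn:cauchy}, this gives, for large $b$,
\[
A_\omega(\sigma)=\frac1{2\pi i}\int_{(b)}L(\tfrac12+u,\pi\times\sigma\omega)\,\tilde w(u)\Theta(u\LL)Q^{nu/2}\frac{du}u .
\]
The $L$-function is entire because $k\neq n$. We shift the contour to $\Re(u)=-b$ and apply the functional equation to obtain
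\[
L_\omega(\sigma)=A_\omega(\sigma)+\kappa_\omega\epsilon(\sigma)\int_{-1}^\infty V_\sigma(\tau)\overline{D_{\omega,\tau}(\sigma)}\,d\tau,
\]
where
\[
V_\sigma(\tau)=\frac1{2\pi i}\int_{(b)}\Gamma_\sigma(u)\Theta(u\LL)Q^{nu/2}e^{-u\tau}\frac{du}u .
\]
We have $V_\sigma(\tau)\ll_b(Q^{n/2+1/16}e^{-\tau})^b$ and $D_{\omega,\tau}(\sigma)\ll e^{C\tau}$. Taking $b$ large shows that the range $\tau>(\frac n2+\frac18)\LL$ contributes $O(Q^{-1})$. In the remaining range, we take $b=1/\LL$ and insert $\Gamma_\sigma(u)=1+g_1u+g_2u^2+O(|u|^3(1+|u|)^C)$, where $g_1,g_2\ll1$. This yields
\[
V_\sigma(\tau)=V(\tau/\LL)-g_1\LL^{-1}V'(\tau/\LL)+g_2\LL^{-2}V''(\tau/\LL)+O(\LL^{-3}).
\]
By the Cauchy-Schwarz inequality and Lemma~\ref{lem:moments}(2), the terms with $V'$ and $V''$ contribute $O(\LL^{-1})$ to the sum in the proposition. By Lemma~\ref{lem:moments}(4), the last term contributes $O(\LL^{-3}\cdot\LL\cdot\LL)$.
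\end{proof}

\subsection{Proof of Main Theorem}\label{sec:conclusion}
Put $\eta=1/(32C_0)$. Choose $\XX$ with $|\XX|\geq16C_0$, and then choose $S$ large enough for Lemmas~\ref{lem:weights} and~\ref{lem:moments}. Let
\[
\VV=\left\{\sigma\in\GG\,:\,|L_\omega(\sigma)M_\omega(\sigma)|\leq\tfrac14\text{ for all }\omega\in\XX\right\}.
\]
We claim that $\nu(\VV)<1-2\eta$ for large $Q$. Suppose not, and put $E_\VV=\sum_{\sigma\in\VV}E_\sigma$. Then $\|E-E_\VV\|^2\leq2\eta+o(1)$, so that
\[
\Re\sum_\VV\nu A_\omega M_\omega=\Re\langle\bx_\omega,E_\VV\rangle\geq1-\sqrt{2\eta C_0}-o(1)=\tfrac34-o(1).
\]
Proposition~\ref{prop:afe} and the definition of $\VV$ now imply that
\[
\Re\sum_\VV\nu\,\epsilon\,\kappa_\omega\overline{A_\omega}M_\omega\leq-\tfrac12+o(1)\qquad\text{for every }\omega\in\XX.
\]
We average this over $\omega$ and apply the Cauchy-Schwarz inequality in $\sigma$, which removes $\epsilon(\sigma)$. By Bessel's inequality and Lemma~\ref{lem:moments}(2) and (3),
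\[
\frac14-o(1)\leq\sum_\VV\nu\,\bigg|\frac1{|\XX|}\sum_\omega\overline{\kappa_\omega}A_\omega\overline{M_\omega}\bigg|^2\leq\bigg\|\frac1{|\XX|}\sum_\omega\overline{\kappa_\omega}\,\by_\omega\bigg\|^2\leq\frac{C_0}{|\XX|}+o(1)\leq\frac1{16}+o(1).
\]
This contradiction proves the claim, and so $\nu(\GG\setminus\VV)\geq\eta$.

By Lemma~\ref{lem:moments}(4), there is a constant $B$ such that the $\sigma$ with $\max_\omega|M_\omega(\sigma)|>B\sqrt\LL$ have total weight at most $\eta/2$. Since $\nu(\sigma)\ll Q^{-m}$ on $\GG$, there remain $\gg Q^m$ elements $\sigma\in\GG$ for which $|L_\omega(\sigma)|\geq(4B\sqrt\LL)^{-1}$ for some $\omega\in\XX$. The corresponding representations $\sigma\omega$ are spherical at infinity, have central characters of finite order, and have analytic conductor $O(Q)$. Each of them arises at most $|\XX|$ times. Theorem~\ref{thm:main} follows upon rescaling $Q$. \qed

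\section{Contribution of the Diagonal Terms}\label{sec:diag}

In this section, we deduce Lemma~\ref{lem:moments} from Proposition~\ref{prop:orth}. We have $c_\omega(d)\ll d^n$, and $c_\omega(d)=0$ for $d\geq Q^\theta$. If $\theta$ is small enough in terms of $n$, the error terms from the proposition therefore add up to $O(Q^{-\delta/2})$ in each of the inner products below. Only the main terms need to be considered.

The element $\mathfrak{a}(\ell)\tr_d$ is orthogonal to $1$ unless $\ell=d=1$. The main term of $\langle\bx_\omega,E\rangle$ is thus $\int V(\tau/\LL)w(e^{-\tau})\,d\tau=1$, which proves (1). By Bessel's inequality, the sums in (4) are bounded by the squared norms of $\sum_dc_\omega(d)[\tr_d]_d$ and $[D_{\omega,\tau}]_1$. Both are $\ll\sum_{\ell\leq Q^m}a_{\pi\times\tilde\pi}(\ell)/\ell\ll\LL$. This proves (4).

For (2) and (3), we use the Fourier-analytic treatment of smooth sieve weights found in Green-Tao \cite{GT}. There are Schwartz functions $\widehat V$ and $\widehat V_0$ such that
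\[
V(y)=\int_\R\widehat V(t)e^{-(1+it)y}\,dt\quad\text{and}\quad V_0(y)=\int_\R\widehat V_0(t)e^{-(1+it)y}\,dt\qquad(y\geq-1).
\]
Nothing else about the shape of $V$ will be used, so the argument also applies to $V'$ and $V''$. Put $u_j=(1+it_j)/\LL$ and $b_p=a_\pi(p)\omega(p)p^{-1/2}$, so that $|b_p|^2=x_p$. Define
\[
\mathsf{L}_p(u)=\sum_{j\geq0}\frac{\omega(p)^j\mathfrak{a}(p^j)}{p^{j(1/2+u)}}=1+b_pp^{-u}\tr_p+\mathsf{R}_p(u).
\]
Here $\mathsf{R}_p(u)$ involves only terms of degree at least two, and $\|\mathsf{R}_p(u)\|^2\leq y_p$ for $\Re(u)\geq0$. Put $\mathsf{M}_p(u)=1-b_pp^{-u}\tr_p$ in the case of $\bx_\omega$, and $\mathsf{M}_p(u)=1-\overline{b_p}\,p^{-u}\overline{\tr}_p$ in the case of $\by_\omega$. A prime will indicate that $\omega$ is replaced by $\omega'$; in the case of $\bx_\omega$, we take $\omega'=\omega$. The main term of $\|\bx_\omega\|^2$ or $\langle\by_\omega,\by_{\omega'}\rangle$ is
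\begin{equation}\label{eqn:fourfold}
\int_{\R^4}\widehat V(t_1)\overline{\widehat V(t_2)}\,\widehat V_0(t_3)\overline{\widehat V_0(t_4)}\,\tilde w(u_1)\overline{\tilde w(u_2)}\prod_{p\notin S}Z_p\;dt,
\end{equation}
where
\[
Z_p=(1-\rho(p))\langle\mathsf{L}_p(u_1),\mathsf{L}'_p(u_2)\rangle+\rho(p)\langle\mathsf{L}_p(u_1)\mathsf{M}_p(u_3),\mathsf{L}'_p(u_2)\mathsf{M}'_p(u_4)\rangle .
\]

Terms of different degrees are orthogonal on ${\rm U}(k)$. Moreover, $\|\tr_p\|=1$, $|\tr_p|\leq k$, and $\rho(p)=1+O(1/p)$. In the case of $\bx_\omega$, we find that
\[
Z_p=1+x_p(p^{-u_1}-p^{-u_3})(p^{-\overline u_2}-p^{-\overline u_4})+O(\ve_p).
\]
In the case of $\by_\omega$, the components of $\mathsf{L}_p(u_1)\mathsf{M}_p(u_3)$ of degrees $-1$, $0$, and $1$ are
\[
-\overline{b_p}\,p^{-u_3}\overline{\tr}_p,\qquad1-x_pp^{-u_1-u_3}|\tr_p|^2,\qquad b_pp^{-u_1}\tr_p+O(\sqrt{x_py_p}),
\]
and the rest has norm $O(\sqrt{y_p})$. Writing $\chi=\omega\overline{\omega'}$, we get
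\[
Z_p=1+x_p\left(\chi(p)p^{-u_1-\overline u_2}+\overline\chi(p)p^{-u_3-\overline u_4}-p^{-u_1-u_3}-p^{-\overline u_2-\overline u_4}\right)+O(\ve_p).
\]
The implied constants in these expansions do not depend on $S$ or $\XX$. The same estimates show that the sums leading to \eqref{eqn:fourfold} converge absolutely.

Let $\zeta_\chi(z)=L^S(1+z,\pi\chi\times\tilde\pi)$. Its Euler factor at $p$ is $1+x_p\chi(p)p^{-z}+O(y_p)$. By \eqref{eqn:H}, once $S$ contains all primes up to a bound depending only on $\pi$, we have
\begin{equation}\label{eqn:ratio}
\prod_{p\notin S}|Z_p|\leq2\left|\frac{\zeta_\chi(u_1+\overline u_2)\,\zeta_{\overline\chi}(u_3+\overline u_4)}{\zeta_1(z)\,\zeta_1(z')}\right|.
\end{equation}
Here $(z,z')=(u_1+\overline u_4,u_3+\overline u_2)$ in the first case, and $(z,z')=(u_1+u_3,\overline u_2+\overline u_4)$ in the second. The product is always $O(\LL^4)$, because $\sum_px_pp^{-2/\LL}\leq\log\LL+O(1)$. We may therefore restrict \eqref{eqn:fourfold} to $|t_j|\leq\sqrt\LL$ at the cost of $o(1)$.

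In this range, $\tilde w(u_j)=1+o(1)$, and $\zeta_1(z)=(R_S+o(1))/z$ for a constant $R_S>0$. If $\chi=1$, the constant $R_S$ cancels, and the right-hand side of \eqref{eqn:ratio} is at most $(2+o(1))\prod_j(1+|t_j|)$. This proves (2), with $C_0$ depending only on $\widehat V$ and $\widehat V_0$. If $\chi\neq1$, then $\chi$ ramifies at a prime where $\pi$ does not, so $\pi\chi\not\cong\pi$ and $\zeta_\chi$ is holomorphic at $0$. The same holds for $\zeta_{\overline\chi}$. The right-hand side of \eqref{eqn:ratio} is then $O(\LL^{-2}\prod_j(1+|t_j|))$, which proves (3). \qed

\section{Contribution of the Off-Diagonal Terms}\label{sec:off}

This section is devoted to Proposition~\ref{prop:orth}. Until Section~\ref{sec:completion}, we let $\varphi$ be any cusp form as in Section~\ref{sec:fourier}, and we put $\varphi'(g)=\overline{\varphi({}^tg^{-1})}$.

\subsection{A Functional Equation}
For real $s$ and $t$, define
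\[
I^\varphi_l(s,t)=\int_{X_l}|\Phi_l(g)|^2N(g)^{-s}\sum_{v\in\PP^{l-1}(\Q)}r_v(g)^{-t}\,dg\ \in[0,\infty].
\]
The next lemma is an $L^2$ form of the exchange of roots used in \cite{GRS,JPSS}.

\begin{lemma}\label{lem:FE}
We have $I_m^\varphi(s,t)=I_m^{\varphi'}(-s,t+ns)$ and $I_m^\varphi(s,t)\leq I_n^\varphi(s,t)$.
\end{lemma}

\begin{proof}
The lines in $\PP^{j-1}(\Q)$ with non-zero $j$-th coordinate form the $P_j(\Q)$-orbit of ${}^te_j$, whose stabilizer is $G_{j-1}(\Q)$. The sum over the remaining lines is invariant under $Y_{j-1}(\A)G_{j-1}(\Q)$. Unfolding the orbit and applying \eqref{eqn:parseval} to the rest, we obtain $I^\varphi_l=\sum_{j\leq l}T^\varphi_j$, where
\[
T^\varphi_j(s,t)=\int_{Z(\A)Y_j(\A)G_{j-1}(\Q)\backslash G(\A)}|\Phi_j|^2f\,dg,\qquad f=N^{-s}r_{{}^te_j}^{-t}.
\]
This proves the inequality. It remains to prove the functional equation for each $T_j$.

Let $B=\{1,\dots,j-1\}$. For $j\leq i\leq n$, let $Y^{(i)}$ be the unipotent radical of the parabolic subgroup attached to the ordered partition
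\[
\{j\},\dots,\{i-1\},\ B\cup\{i\},\ \{i+1\},\dots,\{n\}.
\]
Let $\Phi^{(i)}$ be the Fourier coefficient of $\varphi$ along $Y^{(i)}$ with respect to $\psi(\sum_{a\geq j}y_{a,a+1})$. Then $Y^{(j)}=Y_j$ and $\Phi^{(j)}=\Phi_j$. Every $Y^{(i)}$ fixes the row $e_n$ and the column ${}^te_j$, so $f$ is left invariant under every $Y^{(i)}(\A)$. We claim that
\begin{equation}\label{eqn:exchange}
\int_{Z(\A)Y^{(i)}(\A)G_{j-1}(\Q)\backslash G(\A)}|\Phi^{(i)}|^2f\,dg
\end{equation}
is independent of $i$.

Put $Y=Y^{(i)}\cap Y^{(i+1)}$. Then $Y^{(i)}=YR$ and $Y^{(i+1)}=YR'$, where $R$ and $R'$ are the vector groups with entries in the positions $B\times\{i+1\}$ and $\{i\}\times B$, respectively. Both normalize $Y$ and preserve its character. The commutator of $x\in R$ and $x'\in R'$ has the single off-diagonal entry $\pm x'x$, in position $(i,i+1)$. Let $\Phi_Y$ be the Fourier coefficient of $\varphi$ along $Y$. It follows that the Fourier coefficients of $x\mapsto\Phi_Y(xg)$ on $R(\Q)\backslash R(\A)$ are the numbers $\Phi^{(i)}(x'g)$ with $x'\in R'(\Q)$. By Parseval's identity and unfolding, \eqref{eqn:exchange} equals
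\[
\int_{Z(\A)Y(\A)R(\Q)R'(\Q)G_{j-1}(\Q)\backslash G(\A)}|\Phi_Y|^2f\,dg .
\]
Interchanging the roles of $R$ and $R'$ gives the same expression for $i+1$, which proves the claim.

Finally, let $\varpi$ be the permutation matrix that fixes $B$ and reverses $j,\dots,n$, and put $g^\iota=\varpi\,{}^tg^{-1}$. The map $y\mapsto\varpi\,{}^ty^{-1}\varpi^{-1}$ sends $Y^{(n)}$ onto $Y_j$ and inverts the character. Hence $\Phi^{(n)}(g)=\overline{\Phi_j'(g^\iota)}$, where $\Phi_j'$ is formed with $\varphi'$. The map $\iota$ preserves Haar measure, inverts $|\det g|$, and interchanges $\|e_ng\|$ with $\|g^{-1}\,{}^te_j\|$. Thus it fixes $r_{{}^te_j}$ and sends $N$ to $r_{{}^te_j}^n/N$. For $i=n$, the integral \eqref{eqn:exchange} is therefore $T_j^{\varphi'}(-s,t+ns)$.
\end{proof}

\subsection{Lattices with Short Vectors}
We combine this functional equation with convexity, much as one does for multiple Dirichlet series \cite{DGH}. The resulting self-improvement is similar to that in Heath-Brown's quadratic large sieve \cite{HB}.

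\begin{lemma}\label{lem:convex}
The integral $J^\varphi(s,t)=\int_{X_m}|\Phi_m|^2N^{-s}r^{-t}\,dg$ is finite for $t=m$ and every $s>0$.
\end{lemma}

\begin{proof}
Let $\mathcal{C}\subset\R^2$ be the set on which $J^\varphi$ and $J^{\varphi'}$ are both finite. It is convex by H\"older's inequality. By \eqref{eqn:parseval}, $J^\varphi(s,0)=\int_{X_n}|\varphi|^2N^{-s}dg$. This is the integral of $|\varphi|^2$ over $Z(\A)G(\Q)\backslash G(\A)$ against a mirabolic Eisenstein series, which converges for $s>1$. Similarly, $J^\varphi(0,t)\leq I_n^\varphi(0,t)$, and the latter is the integral of $|\varphi|^2$ against a product of two such series, which converge for $t>n$. Since $\varphi$ and $\varphi'$ are rapidly decreasing, $\mathcal{C}$ contains $(s,0)$ for $s>1$ and $(0,t)$ for $t>n$. Its interior therefore contains $(s,m)$ for all $s\geq1$. By \eqref{eqn:packing} and Lemma~\ref{lem:FE},
\[
(s,t)\in\mathcal{C}\ \text{ and }\ t>m\quad\Longrightarrow\quad(-s,t+ns)\in\mathcal{C}.
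\]

Let $s_0$ be the infimum of those $s$ for which $(s,m)$ is interior to $\mathcal{C}$, and suppose that $s_0>0$. Then $(-s_0,m+ns_0)$ and $(1,0)$ lie in the closure of $\mathcal{C}$. The segment joining them passes through $(s_1,m)$, where
\[
s_1=\frac{(n-m)s_0}{m+ns_0}<s_0,
\]
because $n\leq2m$. An open segment joining a point of the closure of a convex set to an interior point lies in the interior. So $(s,m)$ is interior for all $s>s_1$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $F$ be as in \eqref{eqn:F}, let $\Omega\subset P(\A)$ be compact, and put $F^\Omega(h)=\sup_{b\in\Omega}|F(hb)|$. For every $s>0$, we have
\[
\int_{[P]}F^\Omega(ha)^2\Delta(ha)\,dh\ll_{\varphi,\Omega,s}N(a)^s\qquad(a\in H(\A)).
\]
\end{lemma}

\begin{proof}
By the Dixmier-Malliavin theorem \cite{DM}, $\varphi$ is a finite sum of convolutions of smooth vectors $\varphi_i$ with test functions. Hence there is a compact set $\Omega'\subset G(\A)$ such that
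\[
F^\Omega(h)^2\ll|\det h|^{m-n}\sum_i\int_{\Omega'}|\Phi_{i,m}(hg)|^2\,dg,
\]
where $\Phi_{i,m}$ is formed with $\varphi_i$. For $g\in\Omega'$, we have $N(hg)\asymp N(h)$ and $r(hg)\asymp r(h)$. The closed subgroup $P'=Z(\A)Y_m(\A)P(\A)$ has left Haar measure $|\det h|^{m-n}N(h)\,dz\,dy\,dh$. By left invariance, the measure of $P'\cap g\Omega'^{-1}$ is at most that of $P'\cap\Omega'\Omega'^{-1}$, for every $g\in G(\A)$. Interchanging the integrations therefore gives
\[
\int_{P(\Q)\backslash P(\A)}F^\Omega(h)^2\Delta(h)N(h)^{-s}\,dh\ll\sum_iJ^{\varphi_i}(s,m)<\infty .
\]
We apply this with $\{z_\tau:|\tau|\leq1\}\,\Omega$ in place of $\Omega$, and restrict the integral to the elements $haz_\tau$ with $h\in P^1$ and $|\tau|\leq1$. The lemma follows.
\end{proof}

\subsection{Counting Torsion Points}
Fix an integer $e\geq1$, and put $d_0=d\prod_{p\in S}p^e$. Fix a smooth function $w_0\geq0$ of integral one, supported in the unit ball of $\R^k$. For $y\in\A^k$, let $q'(y)=\prod_{p\nmid d_0}\max(1,\|y_p\|)$. For $z\in\R_+$ and $0<\ve\leq1$, define
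\[
\mathcal{K}_{z,\ve}(y)=w\left(\frac{q'(y)}Q\right)\cdot d_0^k\prod_{p|d_0}\mathbf{1}_{d_0\Z_p^k}(y_p)\cdot(\ve z)^{-k}w_0\left(\frac{y_\infty}{\ve z}\right)
\]
and $\mathcal{N}_{z,\ve}(\n(x)g)=\sum_{\gamma\in\Q^k}\mathcal{K}_{z,\ve}(g^{-1}(x+\gamma))$. For any continuous function $f$ on $[P]$ that is non-negative or compactly supported, unfolding gives
\begin{equation}\label{eqn:unfold}
\int_{[H]}\int_{\A^k}\mathcal{K}_{z,\ve}(y)f(g\,\n(y))\,dy\,dg=\int_{[P]}f\,\mathcal{N}_{z,\ve}\,dh .
\end{equation}

\begin{lemma}\label{lem:count}
If $N(z)=z^{-k}\leq Q^{m-1/4}$, then for $h\in P^1$,
\[
Q^{-m}\mathcal{N}_{z,\ve}(h)=c_S\rho(d)+O\left(d^m\ve^{-m}Q^{-1/(8m)}\Delta(hz)\right).
\]
\end{lemma}

\begin{proof}
Let $\Psi(v',v_m)=w(v_m)w_0(-v'/(\ve v_m))$ on $\R^k\times\R$. It has bounded support and Lipschitz constant $O(1/\ve)$, and $\int\Psi=\ve^k\int w(t)t^kdt$. If $\Lambda\subset\R^m$ is a lattice with successive minima $l_1\leq\dots\leq l_m$, then
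\begin{equation}\label{eqn:riemann}
\sum_{v\in v_0+\Lambda}\Psi(v/R)=\frac{R^m\int\Psi}{{\rm covol}(\Lambda)}+O\left(\ve^{-1}(1+R/l_1)^{m-1}\right).
\end{equation}
Indeed, if $l_m\leq R$, we use a fundamental domain of diameter $O(l_m)$ and the relation ${\rm covol}(\Lambda)\asymp\prod l_i$. If $l_m>R$, the sum and the main term are both $O(\prod_{i<m}(1+R/l_i))$.

We may assume that the finite part of $h=\n(x)g$ lies in $P(\widehat\Z)$. Write $N=N(z)$ and $r=r(hz)$. These are the covolume and the minimum of the lattice $(h_\infty z)^{-1}\Z^m$. Writing $\gamma=a/q$ in lowest terms, we have
\[
\mathcal{N}_{z,\ve}(h)=d_0^k\,\ve^{-k}N\sum_{(a,q)}\Psi\left(Q^{-1}(h_\infty z)^{-1}\binom{-a}{q}\right).
\]
The sum is over primitive vectors $(a,q)\in\Z^m$ with $(q,d_0)=1$ and $a\equiv-qx\pmod{d_0}$. These two congruence conditions define $\phi(d_0)$ cosets of $d_0\Z^m$, whose union is stable under multiplication by units modulo $d_0$.

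We remove primitivity by M\"obius inversion over common divisors $b$ coprime to $d_0$. Only $b\ll Q/r$ contribute, and we apply \eqref{eqn:riemann} to each coset with $R=Q/b$. The errors add up to
\[
\ll d_0\,\ve^{-1}\sum_{b\ll Q/r}\left(\frac Q{br}\right)^{m-1}\ll d_0\,\ve^{-1}(Q/r)^{m-1/2}.
\]
Since $N^{-1}\ll r^{-m}$, extending the sum of the main terms to all $b$ introduces an error of the same size. The completed main term of $\mathcal{N}_{z,\ve}(h)$ is
\[
Q^m\,\frac{\phi(d_0)}{d_0}\prod_{p\nmid d_0}(1-p^{-m})\int w(t)t^k\,dt=c_S\rho(d)Q^m .
\]
The total error is $O(d^m\ve^{-m}N(Q/r)^{m-1/2})$. To conclude, we note that
\[
N(Q/r)^{m-1/2}=Q^m\,(N^{1/m}/Q)^{1/2}\,\Delta(hz)^{1-1/(2m)}\ll Q^{m-1/(8m)}\Delta(hz).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:orth}}\label{sec:completion}
By Section~\ref{sec:fourier}, there is a smooth vector in $\pi\omega$, spherical at all $p\notin S$, for which the restriction of $|\det|^{-(n-m)/2}W$ to $H(\A)$ has the component $\xi_p$ at $p\in S$ and the component $\xi_\infty(g)w(|\det g|)$ at infinity. By Shintani's formula for $G$, its component at $p\notin S$ is
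\[
\sum_{\lambda_k\geq0}\omega(p)^{|\lambda|}s_\lambda(\alpha_p)\,p^{-|\lambda|/2}\,W_{p,\lambda}.
\]
The function $F_\omega$ attached to this vector by \eqref{eqn:F} therefore satisfies
\[
f_{D_{\omega,\tau}}(h)=F_\omega(hz_\tau)\qquad(h\in P^1).
\]
By \eqref{eqn:shintani}, multiplying $D$ by $\tr_p$ or $\overline{\tr}_p$ amounts to applying to $f_D$ the normalized Hecke operator attached to $K_p\,{\rm diag}(p^{\mp1},1,\dots,1)K_p$, where $H(\Q_p)$ acts on the right through $H(\A)/\R_+=H^1$. Hence $f_{D_i}$ is a linear combination, with bounded coefficients, of at most $d^C$ functions
\[
f_i(h)=F_{\omega_i}(h\,t_iz_i).
\]
Here $t_i\in\prod_{p|d}H(\Q_p)$, the matrices $d\,t_i^{\pm1}$ are integral, and $z_i$ now denotes the element of $\R_+$ for which $N(t_iz_i)=e^{\tau_i}$. We have $N(z_i)\leq de^{\tau_i}\leq Q^{m-1/4}$. In view of \eqref{eqn:isometry}, it suffices to prove that
\begin{equation}\label{eqn:goal}
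\sum_{(q(x),d_0)=1}w\left(\frac{q(x)}Q\right)\int_{[H]}(f_1\overline{f_2})(g\,\n(x))\,dg=\mathcal{N}_0\int_{[P]}f_1\overline{f_2}\,dh+O(d^CQ^{m-\delta}),
\end{equation}
where $\mathcal{N}_0=c_S\rho(d)Q^m$. Since $\xi_\infty$ is arbitrary in what follows, this also gives the last assertion of the proposition.

We may assume that $z_1\leq z_2$. We choose $e$ so that every $F_\omega$ is right invariant under $\n(p^e\Z_p^k)$ for $p\in S$. Then $f_i$ is right invariant under $\n(d_0\widehat\Z^k)$. Let $f_i^*(h)$ be the supremum, over $y\in\R^k$ with $|y|\leq1$, of the absolute values of $F_{\omega_i}(ht_iz_i\,\n(y))$ and its first derivatives in $y$. Define $f_i^{**}$ in the same way with $|y|\leq3$. The derivatives are again functions of the form \eqref{eqn:F}, and $\Delta(hz_i)\leq d^C\Delta(ht_iz_i)$. Lemma~\ref{lem:slice} thus gives, for every $s>0$,
\begin{equation}\label{eqn:mass}
\int_{[P]}f_i^{**}(h)^2\Delta(hz_i)\,dh\ll d^CQ^s .
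\end{equation}

Put $\mathcal{N}=\mathcal{N}_{z_1,\ve}$. If $y$ and $y'$ have the same finite part and lie in the supports of $\mathcal{K}_{z_1,\ve}$ and $\mathcal{K}_{z_i,1}$, then $|y_\infty-y_\infty'|\leq2z_i$. Consequently $f_i^*(g\,\n(y))\leq f_i^{**}(g\,\n(y'))$. By \eqref{eqn:unfold}, Lemma~\ref{lem:count}, and \eqref{eqn:mass},
\begin{equation}\label{eqn:upper}
\int_{[P]}(f_i^*)^2\,\mathcal{N}\,dh\leq\int_{[P]}(f_i^{**})^2\,\mathcal{N}_{z_i,1}\,dh\ll d^CQ^{m+s}.
\end{equation}

The sum over $x$ in \eqref{eqn:goal} is an integral over the finite ad\`elic vectors supported away from $d_0$. Let $y$ be in the support of $\mathcal{K}_{z_1,\ve}$, and let $x$ be its component away from $d_0$ and infinity. Then $f_i(g\,\n(y))=F_{\omega_i}(g\,\n(x)t_iz_i\,\n(y_\infty/z_i))$, with $|y_\infty/z_i|\leq\ve$. By the mean value theorem and \eqref{eqn:unfold}, the left-hand side of \eqref{eqn:goal} equals
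\[
\int_{[P]}f_1\overline{f_2}\,\mathcal{N}\,dh+O\left(\ve\int_{[P]}f_1^*f_2^*\,\mathcal{N}\,dh\right).
\]
The error term is $O(\ve d^CQ^{m+s})$ by \eqref{eqn:upper}. Replacing $\mathcal{N}$ by $\mathcal{N}_0$ in the main term costs at most
\[
\left(\int_{[P]}|f_1|^2|\mathcal{N}-\mathcal{N}_0|\right)^{1/2}\left(\int_{[P]}|f_2|^2(\mathcal{N}+\mathcal{N}_0)\right)^{1/2}\ll d^CQ^{m+s}\left(\ve^{-m}Q^{-1/(8m)}\right)^{1/2}.
\]
Here we used Lemma~\ref{lem:count} and \eqref{eqn:mass} for the first factor, and \eqref{eqn:mass} and \eqref{eqn:upper} for the second. Taking $\ve=Q^{-1/(16m^2)}$ and $s$ small gives \eqref{eqn:goal}. \qed

\section{The Harmonic Weights}\label{sec:weights}

It remains to prove Lemma~\ref{lem:weights}.

\subsection{The Projections}
Let $\sigma\in\FF$, let $x$ have order $q=q(\sigma)$, and assume that $(q,d)=1$. For a factorizable $\phi\in\sigma$ with $\overline\psi$-Whittaker function $W_\phi$, unfolding gives
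\[
\int_{[H]}f_D(g\,\n(x))\phi(g)\,dg=\int_{U_k(\A)\backslash H^1}W_D(g)\psi(e_kgx)W_\phi(g)\,dg .
\]
It suffices to show, for $p\notin S$, that the local integral formed with $W_{p,\lambda}$ is $s_\lambda(\beta_p)$ times the one formed with $W_{p,0}$. For $p\nmid q$, this follows from \eqref{eqn:shintani} after averaging $W_\phi$ over $K_p$.

Let $p^a\,\|\,q$ with $a\geq1$, so that $\lambda_k\geq0$. If $\lambda_k\geq1$, then $W_{p,\lambda}(g)\psi(e_kgx_p)$ is invariant under the scalar units congruent to $1$ modulo $p^{a-1}$. The central character of $\sigma_p$ is non-trivial on these, so the local integral vanishes, as does $s_\lambda(\beta_p)$. If $\lambda_k=0$, the row $e_kg$ is primitive on the support of $W_{p,\lambda}$. We split the integral according to its class $v$ modulo $p^a$; on each piece, $\psi(e_kgx_p)=\psi(vx_p)$. After translating $\phi$ by an element of $K_p$, we may take $v=e_k$. That piece is a constant multiple of $\delta_k^{-1/2}(p^\lambda)\int_{K_1(p^a)}W_\phi(p^\lambda\kappa)\,d\kappa$, and \eqref{eqn:shintani} applies again. This proves the first statement of the lemma.

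\subsection{The Total Mass}
Let $x$ have order $q$ coprime to $S$. The function $E(\cdot,x)$ is cuspidal, because at $p\in S$ it lies in the Bernstein component of $\tilde\sigma_p^0$. Splitting the Poincar\'e series according to $e_k\gamma g$ modulo $q$, we write
\begin{equation}\label{eqn:split}
E(g,x)=\sum_v\psi(vx)E^v(g),
\end{equation}
where $v$ runs over the primitive rows in $(\Z/q\Z)^k$. The functions $E^v$ are translates of $E^{e_k}$, which is invariant under $K_1(q)=\prod_{p^a\|q}K_1(p^a)$. Hence every constituent of $E(\cdot,x)$ whose central character is primitive modulo $q$ is the conjugate of a member of $\FF$ with $q(\sigma)=q$.

To bound the remaining constituents, let $p|q$, and let ${\rm Av}_p$ be the average over the group $B_p$ of scalars $b\in(\Z/q\Z)^\times$ with $b\equiv1\pmod{q/p}$. By positivity and Parseval's identity on $(q^{-1}\Z/\Z)^k$,
\[
\sum_{q(x)=q}\int_{[H]}|{\rm Av}_pE(g,x)|^2\,dg\leq\frac{q^k}{|B_p|}\int_{[H]}\sum_{\mathcal{O}}\bigg|\sum_{v\in\mathcal{O}}E^v(g)\bigg|^2dg,
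\]
where $\mathcal{O}$ runs over the $B_p$-orbits of primitive rows. We may take $g$ in a fixed compact set with finite part in $H(\widehat\Z)$. The rows $e_k\gamma$ that contribute to the Poincar\'e series then lie in a fixed finite set, so the last integral is $O(1)$. If $p\leq\sqrt Q$ and $Q$ is large, these rows are distinct modulo $q/p$. In that case, Parseval's identity shows that the integral equals $\int_{[P]}|f_1|^2dh=1$, where $f_1$ is the series $f_D$ with $D=1$. Since $|B_p|\geq p-1$, summing over $q$ and $p$ gives
\begin{equation}\label{eqn:total}
\nu(\FF)\geq1-\zeta(2)\sum_{p\notin S}\frac1{p(p-1)}-o(1).
\end{equation}
This is at least $1-\eta/3$ when $S$ contains enough primes and $Q$ is large.

Next, the spherical Hecke algebra of $H(\R)/\R_+$ acts on $E$ through its action on $\xi_\infty$. By the last assertion of Proposition~\ref{prop:orth} and the Stone-Weierstrass theorem, the spectral measure of $E$ on the spherical unitary dual converges vaguely to that of $\xi_\infty/\|\xi_\infty\|$ in $L^2(U_k(\R)\R_+\backslash H(\R),\psi)$. The latter is a probability measure. It is supported on the tempered spectrum, because $U_k(\R)$ is amenable. Hence a suitable bounded open set of parameters, with real parts smaller than $\frac1{2(n^2+1)}$ in absolute value, carries all but $\eta/3$ of the mass of $E$ for large $Q$. Let $\GG_0$ be the set of $\sigma\in\FF$ with parameters in this set. Then $\nu(\GG_0)\geq1-2\eta/3$.

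\subsection{Removal of the Weights}
For $\sigma\in\GG_0$ with $q(\sigma)=q$, put
\[
\mathcal{D}_\sigma(s)=\sum_\ell\frac{b(\ell)}{\ell^s}=\prod_{p\notin S}\sum_{\lambda_k\geq0}\frac{|s_\lambda(\beta_p)|^2}{p^{|\lambda|s}}=L^S(s,\sigma\times\tilde\sigma)\prod_{p|q}(1-p^{-s}),
\]
and let $\mathcal{R}(\sigma)$ be its residue at $s=1$. We first show that
\begin{equation}\label{eqn:atom}
\nu(\sigma)\ll Q^{-m}\,\mathcal{R}(\sigma)^{-1}.
\end{equation}
Let $i_q$ be the number of primitive rows modulo $q$, which is the index of $K_1(q)$. Let $\phi\in\sigma$ be a smooth unit vector that is invariant under $K_1(q)$ and under $K_p$ for all other $p\notin S$. Let $W_S$ be the restriction of $W_\phi$ to $H(\R)\prod_{p\in S}H(\Q_p)$. Then
\[
\bigg|\int_{[H]}E^{e_k}\phi\,dg\bigg|^2=i_q^{-2}\bigg|\int\xi\,W_S\bigg|^2\leq i_q^{-2}\int_{{\rm supp}\,\xi}|W_S|^2 .
\]
For a Schwartz function $\Psi$ on $\A^k$, the integral $\int_{U_k(\A)\backslash H(\A)}|W_\phi(g)|^2\Psi(e_kg)|\det g|^sdg$ has a simple pole at $s=1$, whose residue is a fixed multiple of $\int\Psi$ (see \cite{JS}). At $p\notin S$, take $\Psi_p$ to be the characteristic function of $e_k+q\Z_p^k$. At the remaining places, take a fixed non-negative function that is at least $1$ on a sufficiently large compact set. By \eqref{eqn:shintani}, the integral is $\gg i_q^{-1}\mathcal{D}_\sigma(s)\int_{{\rm supp}\,\xi}|W_S|^2$ for $1<s<2$. Letting $s\to1$, we get
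\[
i_q^{-1}\,\mathcal{R}(\sigma)\int_{{\rm supp}\,\xi}|W_S|^2\ll q^{-k}.
\]
The projection of each $E^v$ to $\overline\sigma$ therefore has squared norm $\ll(i_qq^k\mathcal{R}(\sigma))^{-1}$. Applying Parseval's identity to \eqref{eqn:split} gives \eqref{eqn:atom}.

We finally show that $\mathcal{R}(\sigma)\gg1$ outside a subset of $\GG_0$ of weight at most $\eta/3$. All primes below lie outside $S$. Put $T=Q^{\theta/2}$ and $b'(p)=|a_\sigma(p)|^2\mathbf{1}_{p\nmid q}\leq b(p)$. By Proposition~\ref{prop:orth}, the vectors $[|\tr_p|^2]_p-\rho(p)E$ with $p\leq T^2$ have bounded norms, and the inner product of any two distinct ones is $O(Q^{-\delta/2})$. By Bessel's inequality, $\sum_\FF\nu\,b'(p)^2\ll1$, and
\[
\sum_\FF\nu\,\bigg|\sum_{p\in\mathcal{P}}\frac{b'(p)-\rho(p)}p\bigg|^2\ll\sum_{p\in\mathcal{P}}\frac1{p^2}+o(1)
\]
for every set $\mathcal{P}$ of primes up to $T^2$. By the inequalities of Markov and Chebyshev, there is a constant $B$ such that, outside a set of weight at most $\eta/3$,
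\begin{gather*}
\sum_{p\leq T}\frac{b'(p)}p\geq\log\LL-B,\qquad\sum_{p\leq T}\frac{b'(p)^2}{p^2}\leq B,\\
\sum_{p\leq T}\frac{b'(p)\log p}p\leq B\LL,\qquad\sum_{T<p\leq T^2}\frac{b'(p)}p\geq\frac12 .
\end{gather*}
Let $\GG$ be the set of $\sigma\in\GG_0$ that satisfy these four inequalities.

The first two give $\prod_{p\leq T}(1+b'(p)/p)\gg\LL$. When this product is expanded as a sum over squarefree $\ell$, the third shows that the terms with $\ell\leq Q^{2B}$ contribute at least half of it. Since $b'(p)/p\ll p^{-2/(k^2+1)}$, the fourth shows that, for any fixed $j$, the sum of $b(\ell)/\ell$ over products of $j$ distinct primes in $(T,T^2]$ is $\gg_j1$. Therefore
\[
\sum_{T^j\leq\ell\leq T^{2j}Q^{2B}}\frac{b(\ell)}\ell\gg_j\LL .
\]
On the other hand, Mellin inversion and the convexity bound for $L(s,\sigma\times\tilde\sigma)$ give
\[
\sum_\ell\frac{b(\ell)}\ell\,w\left(\frac\ell X\right)=\mathcal{R}(\sigma)+O(Q^CX^{-1/4}).
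\]
Fix $j$ so that $T^j\geq Q^{4C+4}$, and integrate against $d^\times X$ over $T^j/2\leq X\leq2T^{2j}Q^{2B}$. We obtain $\LL\ll(\mathcal{R}(\sigma)+O(Q^{-1}))\LL$, so that $\mathcal{R}(\sigma)\gg1$ on $\GG$. Together with \eqref{eqn:atom}, this completes the proof of Lemma~\ref{lem:weights}. \qed

\end{document}
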